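# Gabriel's conjecture, sharp bounds for the Cauchy integral, and the entropy of projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gabriel's conjecture: if a convex curve $C$ lies inside a convex curve $\Gamma$ and $f$ is holomorphic inside and on $\Gamma$, then $\int_C|f|^p\,ds\le 2\int_\Gamma|f|^p\,ds$. More generally, if almost every line meets the inner curve at most $N$ times, the sharp constant is $N$. The proof flattens the plane by real-linear maps that depend holomorphically on a parameter. The same method gives the sharp bound $\cot(\pi/4N)$ for the Cauchy singular integral on such curves. It also bounds analytic capacity from below by the entropy of projections, which extends the planar theorem of Chang and Tolsa from $L^2$ to $L\log L$.

## 1. Results

A *curve system* is a finite or countable union $E\subset\mathbb C$ of rectifiable Jordan arcs, with length measure $ds=d\mathcal H^1|_E$. It has *order at most $N$* if almost every line meets it in at most $N$ points. Convex curves have order at most $2$, and real algebraic curves of degree $N$ have order at most $N$. By Crofton's formula, a system of order at most $N$ has length at most $\pi Nr$ in any disc of radius $r$.

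### 1.1. Gabriel's problem

The Fejér–Riesz inequality [9] bounds the integral of $|f|^p$ over a diameter of a disc by half its integral over the circle. Its sharp harmonic analogue is due to Kayumov, Ponnusamy and Sairam Kaliraj [14] and to Melentijević and Božin [15].

The general question behind these inequalities is Gabriel's problem: find the least $A$ such that
$$\int_C|f|^p\,ds\le A\int_\Gamma|f|^p\,ds \tag{1}$$
whenever $C$ is a convex curve inside a convex curve $\Gamma$ and $f$ is holomorphic inside and on $\Gamma$.

Gabriel proved that $A=2$ is the sharp constant when $\Gamma$ is a circle [11]. He obtained an absolute constant in general [12] and conjectured that $2$ always suffices. The work of Carlson, Beurling and others is surveyed and extended by Granados [13]. The best constant on record is $3.6$; see [13] and [3].

**Theorem 1.** *Let $\Omega$ be a bounded convex domain and $E\subset\Omega$ a curve system of order at most $N$. For $0<p<\infty$ and every $f$ in the Smirnov class $E^p(\Omega)$,*
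$$\int_E|f|^p\,ds\le N\int_{\partial\Omega}|f|^p\,ds. \tag{2}$$
*The same holds with $|f|^p$ replaced by any continuous $U\ge0$ on $\overline\Omega$ such that $\log U$ is subharmonic in $\Omega$. The constant $N$ is best possible for every $\Omega$, $p$ and $N$. In particular, (1) holds with $A=2$, and this is best possible for every $\Gamma$.*

The entry in [3] also remarks that $A=2$ fails in general. Theorem 1 shows that this remark is incorrect for (1). It may refer to the stronger inequality studied in [13], which is weighted by the total angle subtended by $C$.

Das [7] proved a harmonic version of (1) when $\Gamma$ is a circle. Corollary 5 gives one for all convex domains, with a constant independent of the domain. We do not claim that this harmonic constant is sharp.

### 1.2. The Cauchy singular integral

Let
$$S_Ef(z)=\frac1{\pi i}\,\mathrm{p.v.}\!\int_E\frac{f(w)\,dw}{w-z}.$$
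David [8] proved that $S_E$ is bounded on $L^2(E)$ for Ahlfors regular curves. Sharp information about its norm has been available for special contours, such as lines, circles, wedges and ellipses; see [1, 2, 10]. In particular, Feldman, Krupnik and Spitkovsky [10] showed that the norm on $N$ parallel lines is $\cot(\pi/4N)$. We prove that this configuration is extremal.

**Theorem 2.** *Every curve system $E$ of order at most $N$ satisfies*
$$\|S_E\|_{L^2(E)\to L^2(E)}\le\cot\frac{\pi}{4N}.$$
*The bound is sharp, even among algebraic curves of degree $N$. The supremum of $\|S_\Gamma\|$ over closed convex curves $\Gamma$ is $1+\sqrt2$.*

By the standard norm identities for Hilbert space projections, it follows that on every closed convex curve the Cauchy projection has norm at most $\sqrt2$ and the Kerzman–Stein operator has norm at most $1$.

### 1.3. Analytic capacity and projections

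Let $\gamma$ denote analytic capacity. Put $x_\theta(z)=\operatorname{Re}(e^{-i\theta}z)$, and let $\mu_\theta$ be the image of a measure $\mu$ under $x_\theta$.

The remaining direction of Vitushkin's conjecture asks whether positive Favard length $\int_0^\pi|x_\theta(K)|\,d\theta$ forces $\gamma(K)>0$. In this direction, Chang and Tolsa [5] proved that
$$\gamma(K)\ge c_I\Big(\int_I\|\mu_\theta\|_2^2\,d\theta\Big)^{-1} \tag{3}$$
for every compact set $K$, probability measure $\mu$ on $K$, and interval $I$.

For a compactly supported probability measure $\nu$ on $\mathbb R$, put $h(\nu)=-\int p\log p\,dx$ if $\nu=p\,dx$, and $h(\nu)=-\infty$ otherwise. The function $\theta\mapsto h(\mu_\theta)$ is $\pi$-periodic, upper semicontinuous and bounded above.

**Theorem 3.** *Let $\Theta\subset\mathbb R/\pi\mathbb Z$ be a closed set of positive measure whose complementary intervals $J$ satisfy $\sum|J|\log(1/|J|)<\infty$. There are a constant $c_\Theta>0$ and a probability measure $\sigma_\Theta$ on $\Theta$ with bounded density such that*
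$$\gamma(K)\ge c_\Theta\exp\int_\Theta h(\mu_\theta)\,d\sigma_\Theta(\theta)$$
*for every compact $K$ and every probability measure $\mu$ on $K$. If $\Theta=\mathbb R/\pi\mathbb Z$, then $d\sigma_\Theta=d\theta/\pi$.*

Thus $\gamma(K)>0$ as soon as $\mu_\theta=p_\theta\,dx$ for almost every $\theta\in\Theta$ and
$$\int_\Theta\int p_\theta\log^+p_\theta\,dx\,d\theta<\infty.$$
The set $\Theta$ may be any interval, and it may also be nowhere dense. Jensen's inequality gives, for every $q>1$,
$$\gamma(K)\ge c_{\Theta,q}\Big(\int_\Theta\|\mu_\theta\|_q^q\,d\theta\Big)^{-1/(q-1)}.$$
For $q=2$ and an interval, this is (3). We do not settle the Favard length question itself.

### 1.4. Method

The maps $L_\lambda z=z+\lambda\bar z$ preserve lines, and they collapse the plane onto a line when $|\lambda|=1$. With suitable weights, Cauchy integrals on the deformed curves are holomorphic in $\lambda$. On the circle $|\lambda|=1$ they become one-dimensional Fourier multipliers.

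This is an interpolation argument in the spirit of Stein [19] and of [6]. Deforming a Cauchy integral with a parameter goes back to Calderón [4], and the kernels $1/L_\lambda z$ occur in the complex-analytic inversion of X-ray transforms [18].

## 2. The flattening maps

Write $\mathbb D$ for the unit disc, $\mathbb T$ for its boundary, and $\mathbb C_\pm$ for the upper and lower half-planes. Let $P_\pm$ be the Riesz projections on $\mathbb R$, and put $H=P_+-P_-$. Thus
$$Hf(x)=\frac1{\pi i}\,\mathrm{p.v.}\!\int\frac{f(t)\,dt}{t-x},$$
and $H$ has Fourier multiplier $\operatorname{sgn}\xi$. On the unit circle,
$$L_{e^{2i\theta}}z=2e^{i\theta}x_\theta(z). \tag{4}$$

Consider segments $\Sigma_j=\{z_j+tT_j:0\le t\le l_j\}$ with $|T_j|=1$. For $f_j\in L^q(0,l_j)$, $1<q<\infty$, extended by zero, put
$$\Phi_j(\zeta)=\frac1{2\pi i}\int\frac{f_j(t)\,dt}{t-\zeta},\qquad \zeta_j(z,\lambda)=\frac{L_\lambda(z-z_j)}{L_\lambda T_j}.$$
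The function $\Phi_j$ belongs to $H^q(\mathbb C_\pm)$ and has boundary values $\pm P_\pm f_j$. If $z=z_j+(\alpha+i\beta)T_j$ with $\alpha,\beta$ real, then
$$\zeta_j(z,\lambda)=\alpha+i\beta\,\frac{1-\lambda\bar T_j^2}{1+\lambda\bar T_j^2}. \tag{5}$$
So for $\pm\beta>0$, the function $\zeta_j(z,\cdot)$ is a Möbius map of $\mathbb D$ onto $\mathbb C_\pm$.

For a given $\theta$, write $c_j=x_\theta(T_j)$. We always discard the finitely many directions for which some $c_j$ vanishes. By (4), at $\lambda=e^{2i\theta}$,
$$|1+\lambda\bar T_j^2|=2|c_j|,\qquad \zeta_j(z,\lambda)=t_j(x_\theta(z)),\qquad\text{where } t_j(x)=\frac{x-x_\theta(z_j)}{c_j}. \tag{6}$$

## 3. Proof of Gabriel's conjecture

For $1<q<\infty$, let $B_q$ be the least constant such that
$$\|P_+u+P_-v\|_q^q\le B_q\big(\|u\|_q^q+\|v\|_q^q\big).$$
It is finite by the theorem of M. Riesz, and $B_2=1$ by orthogonality. Theorem 1 needs only $q=2$.

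**Proposition 4.** *Let $Q$ be a bounded open convex polygon, let $f\in L^q(\partial Q)$, and put*
$$F(z)=\frac1{2\pi i}\int_{\partial Q}\frac{f(w)\,dw}{w-z}.$$
*If $E\subset Q$ is a Borel subset of a curve system of order at most $N$, then*
$$\int_E|F|^q\,ds\le NB_q\int_{\partial Q}|f|^q\,ds.$$

*Proof.* Let $\Sigma_j$ be the sides of $Q$, oriented counterclockwise, and put $f_j(t)=f(z_j+tT_j)$. For $z\in Q$ define, using principal branches,
$$\Psi_z(\lambda)=\sum_j(1+\lambda\bar T_j^2)^{-1/q}\,\Phi_j(\zeta_j(z,\lambda)).$$
Then $\Psi_z(0)=F(z)$.

By convexity, $z$ lies to the left of every side. Hence each $\zeta_j(z,\cdot)$ maps $\mathbb D$ onto $\mathbb C_+$. By (5), its derivative is a constant multiple of $(1+\lambda\bar T_j^2)^{-2}$. The usual isomorphism between $H^q(\mathbb C_+)$ and $H^q(\mathbb D)$ therefore gives
$$(1+\lambda\bar T_j^2)^{-2/q}\,\Phi_j(\zeta_j(z,\lambda))\in H^q(\mathbb D).$$
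It follows that $\Psi_z\in H^q(\mathbb D)$.

*Boundary values.* Represent $P_+f_j$ by the nontangential limit of $\Phi_j$ from above where this limit exists, and by $0$ elsewhere. By (6), for each $z\in Q$ and almost every $\theta$,
$$\Psi_z(e^{2i\theta})=g_\theta(x_\theta(z)),\qquad g_\theta=\sum_j(1+e^{2i\theta}\bar T_j^2)^{-1/q}\,(P_+f_j)\circ t_j.$$
The function $g_\theta$ does not depend on $z$.

Put $u_j=(1+e^{2i\theta}\bar T_j^2)^{-1/q}f_j\circ t_j$. This function is supported on $x_\theta(\Sigma_j)$, and (6) gives $\|u_j\|_q^q=\frac12\|f_j\|_q^q$. An increasing affine substitution commutes with $P_+$, while a decreasing one interchanges $P_+$ and $P_-$. Thus
$$g_\theta=P_+\Big(\sum_{c_j>0}u_j\Big)+P_-\Big(\sum_{c_j<0}u_j\Big).$$
By convexity, the sides with $c_j>0$ have nonoverlapping projections, and so do the sides with $c_j<0$. Therefore
$$\|g_\theta\|_q^q\le\frac{B_q}2\int_{\partial Q}|f|^q\,ds. \tag{7}$$

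*Integration over $E$.* Let $\tau=\tau(z)$ be a unit tangent to $E$ at $z$, which exists almost everywhere. The function $(1+\lambda\bar\tau^2)^{1/q}\Psi_z(\lambda)$ belongs to $H^q(\mathbb D)$ and equals $F(z)$ at $\lambda=0$. The submean inequality gives
$$|F(z)|^q\le\frac1\pi\int_0^\pi2\,|x_\theta(\tau(z))|\;|g_\theta(x_\theta(z))|^q\,d\theta.$$
The factor $|x_\theta(\tau)|$ is the Jacobian of $x_\theta$ on $E$. By Tonelli's theorem and the area formula,
$$\int_E|F|^q\,ds\le\frac2\pi\int_0^\pi\!\!\int_{\mathbb R}\#\big(E\cap x_\theta^{-1}(x)\big)\,|g_\theta(x)|^q\,dx\,d\theta.$$
The counting function is at most $N$ almost everywhere, so (7) completes the proof. ∎

**Proof of Theorem 1.** We first treat $U$. Fix $\varepsilon>0$, and let $v$ solve the Dirichlet problem in $\Omega$ with boundary data $\log(U+\varepsilon)$. Then $U\le e^v$. Let $\tilde v$ be a harmonic conjugate of $v$. The function $F=e^{(v+i\tilde v)/2}$ is holomorphic, and $|F|^2=e^v$ is continuous on $\overline\Omega$.

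Take polygons inscribed in $\partial\Omega$ with mesh tending to zero, and shrink them towards an interior point by factors tending to $1$. This gives convex polygons $Q_n\Subset\Omega$ that eventually contain any given compact subset of $\Omega$. Arclength on $\partial Q_n$ converges weakly to arclength on $\partial\Omega$. Cauchy's formula and Proposition 4 with $q=2$ give
$$\int_{E\cap Q_n}U\,ds\le\int_{E\cap Q_n}|F|^2\,ds\le N\int_{\partial Q_n}e^v\,ds.$$
Letting $n\to\infty$ and then $\varepsilon\to0$ proves the inequality for $U$.

Now let $f\in E^p(\Omega)$. This means that $(f\circ\varphi)(\varphi')^{1/p}\in H^p(\mathbb D)$, where $\varphi:\mathbb D\to\Omega$ is conformal. The domains $\varphi(r\mathbb D)$ are convex by Study's theorem. Apply the inequality just proved to $U=|f|^p$ on these domains and let $r\to1$. This gives (2).

*Sharpness.* Choose a point at which $\partial\Omega$ has a tangent. After a rigid motion, this point is $0$ and $\Omega\subset\mathbb C_+$. Near $0$ the boundary is the graph of a convex function whose slope tends to $0$ at $0$. Put
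$$f_\delta(z)=\delta^{1/p}(z+i\delta)^{-2/p}.$$
On $\overline\Omega$ we have $|f_\delta(x+iy)|^p\le\delta/(x^2+\delta^2)$, and $|f_\delta|^p=O(\delta)$ away from $0$. Hence
$$\limsup_{\delta\to0}\int_{\partial\Omega}|f_\delta|^p\,ds\le\pi.$$

If $E_0\subset\mathbb C_+$ is a compact curve system, then $\delta E_0\subset\Omega$ for small $\delta$, and
$$\int_{\delta E_0}|f_\delta|^p\,ds=\int_{E_0}\frac{ds}{|z+i|^2}.$$
For $N$ long horizontal segments close to $\mathbb R$, the right side is arbitrarily close to $N\pi$. For the boundary of a long thin rectangle close to $\mathbb R$, it is arbitrarily close to $2\pi$. ∎

**Corollary 5.** *Let $\Omega$ and $E$ be as in Theorem 1. Let $u\ge0$ be continuous on $\overline\Omega$ and subharmonic in $\Omega$; for example, $u$ may be the modulus of a harmonic function. For $1<p<\infty$,*
$$\int_Eu^p\,ds\le C_pN\int_{\partial\Omega}u^p\,ds,$$
*where $C_p=2^pB_p$ for $p<2$ and $C_p=4$ for $p\ge2$.*

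*Proof.* In Proposition 4 take $Q=Q_n$ and $f=u|_{\partial Q_n}$. Then $2\operatorname{Re}F$ is a sum of nonnegative half-plane Poisson integrals, one for each side. Its boundary values are at least $u$ except possibly at the vertices. The maximum principle for bounded subharmonic functions gives $u\le2\operatorname{Re}F$. Apply the proposition with $q=p$ and let $n\to\infty$. For $p>2$, apply the case $p=2$ to $u^{p/2}$. ∎

## 4. Proof of Theorem 2

For compactly supported Lipschitz functions $f,g$ on $\mathbb C$, antisymmetry gives
$$\lim_{\varepsilon\to0}\frac1\pi\iint_{|z-w|>\varepsilon}\frac{f(w)g(z)}{w-z}\,ds\,ds=\frac1{2\pi}\iint\frac{f(w)g(z)-f(z)g(w)}{w-z}\,ds\,ds. \tag{8}$$
The integrand on the right is bounded. The operator $S_E$ differs from the operator of this bilinear form only by the unimodular factor $-i\,dw/ds$. We must therefore bound (8) by $\cot(\pi/4N)\|f\|_2\|g\|_2$.

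### Step 1: a holomorphic family

Suppose first that $E$ consists of finitely many disjoint closed segments $\Sigma_j$. Let $a_j(\lambda)$ be a holomorphic square root of $L_\lambda T_j$ in $\mathbb D$. On $\bigoplus_jL^2(0,l_j)$ define
$$(S_\lambda f)_j(t)=Hf_j(t)+2\sum_{k\ne j}\frac{a_j(\lambda)}{a_k(\lambda)}\,\Phi_k\big(\zeta_k(z_j+tT_j,\lambda)\big).$$
For $z\in\Sigma_j$ and $w\in\Sigma_k$, its kernel is $a_ja_k/(\pi iL_\lambda(w-z))$. Hence $\|S_0\|=\|S_E\|$.

As $t$ varies, $\zeta_k(z_j+tT_j,\lambda)$ moves along a line with speed $|a_j/a_k|^2$. Arclength on a line is a Carleson measure in each half-plane, with an absolute constant. If the line is $\mathbb R$ itself, then $2\Phi_k=Hf_k$ on the segment in question. So every block of $S_\lambda$ is bounded uniformly in $\lambda$, and $\langle S_\lambda f,g\rangle$ is a bounded holomorphic function in $\mathbb D$.

It suffices to bound its radial limits almost everywhere, for $f_j,g_j\in C_c^\infty(0,l_j)$.

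### Step 2: the boundary operator

Fix $\theta$ such that all $c_j\ne0$ and almost every fibre of $x_\theta$ meets $E$ at most $N$ times. Almost every $\theta$ has these properties. Write
$$\Sigma_j=\{e^{i\theta}(x+iy_j(x)):x\in I_j\}.$$
In this step $a_j$ means $a_j(e^{2i\theta})$, so $|a_j|^2=2|c_j|$.

Each $\Phi_k$ is bounded and extends continuously to $\mathbb R$ from either side. Let $z\in\Sigma_j$, $x=x_\theta(z)$ and $k\ne j$. By (5), (6) and the Plemelj formula, as $r\to1$,
$$2\Phi_k(\zeta_k(z,re^{2i\theta}))\to(Hf_k)(t_k(x))+\operatorname{sgn}(c_k)\operatorname{sgn}\big(y_j(x)-y_k(x)\big)f_k(t_k(x)).$$
The product of the two signs records the side of $\Sigma_k$ on which $z$ lies. The last term is read as zero if $x\notin I_k$.

By dominated convergence, $S_{re^{2i\theta}}f$ converges in $L^2$ to a limit $f^*$. Put
$$v_k=\operatorname{sgn}(c_k)\,a_k^{-1}f_k\circ t_k,\qquad v_j^*=a_j^{-1}f_j^*\circ t_j.$$
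Both substitutions multiply squared $L^2$ norms by $\frac12$. Since $H(f_k\circ t_k)=\operatorname{sgn}(c_k)(Hf_k)\circ t_k$, we obtain
$$v_j^*=H\Big(\sum_kv_k\Big)+\sum_{k\ne j}\operatorname{sgn}(y_j-y_k)\,v_k\qquad\text{on }I_j.$$

At each $x$, list the segments lying over $x$ in increasing order of height. For $1\le m\le N$, let $V_m(x)$ be the value $v_k(x)$ belonging to the $m$-th of them, or $0$ if there are fewer than $m$. This relabelling preserves the total $L^2$ norm and the sum $\sum_kv_k$. The output on the $m$-th segment is
$$\sum_{n=1}^N\big(HV_n+\operatorname{sgn}(m-n)V_n\big).$$
This expression defines a Fourier multiplier on $L^2(\mathbb R;\mathbb C^N)$. For $\xi>0$ its symbol is the matrix $M=(1+\operatorname{sgn}(m-n))_{m,n}$, and for $\xi<0$ it is $-M^{\mathsf T}$. Hence $\|f^*\|\le\|M\|\,\|f\|$. Step 1 now gives $\|S_E\|\le\|M\|$.

### Step 3: the matrix norm

For $V\in\mathbb C^N$, put $s_0=0$ and $s_m=V_1+\dots+V_m$. Then
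$$V_m=s_m-s_{m-1},\qquad (MV)_m=s_m+s_{m-1}.$$
Extend $(s_m)$ to be odd about $0$ and even about $N$. The extension has period $4N$ and mean zero. Over one period, the sums of $|s_m-s_{m-1}|^2$ and $|s_m+s_{m-1}|^2$ are $4|V|^2$ and $4|MV|^2$ respectively.

Every $4N$-th root of unity $\omega\ne1$ satisfies $|1+\omega|\le\cot(\pi/4N)\,|1-\omega|$. Parseval's identity therefore gives $\|M\|\le\cot(\pi/4N)$.

### Step 4: general curve systems

Fix $f,g$ in (8). Let $\nu$ be length measure on the part of $E$ in an open disc containing their supports. It is a finite measure.

For $\nu$-almost every $z$, two things hold. First, $\nu(\overline B(z,r))/2r\to1$, by the density theorem for rectifiable sets. Second, $z=\psi(t)$ for the arclength parametrization $\psi$ of one of the arcs, at an interior parameter where $|\psi'(t)|=1$. The subarc $\psi([t-r,t+r])$ then lies in $\overline B(z,r)$, and its chord has length $(1+o(1))2r$.

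Given $\varepsilon>0$, Vitali's covering theorem provides finitely many disjoint closed discs $D_j$ of this kind such that:

- their radii are less than $\varepsilon$;
- they carry all but $\varepsilon$ of the mass of $\nu$;
- the chord in $D_j$ has length within $\varepsilon\nu(D_j)$ of $\nu(D_j)$.

A line that meets a chord also meets the corresponding subarc. So the union of the chords has order at most $N$, and Steps 1–3 apply to it.

As $\varepsilon\to0$, length measure on the chords converges weakly to $\nu$. The integrand on the right of (8) is bounded and is continuous off the diagonal, which is $\nu\times\nu$-null. The inequality therefore passes to the limit.

Finally, $N$ parallel lines give equality by [10]. Any compact part of two parallel lines lies on the boundary of a rectangle. Hence the supremum over closed convex curves is $\cot(\pi/8)=1+\sqrt2$. ∎

## 5. Proof of Theorem 3

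### 5.1. Known facts

Let $c(z_1,z_2,z_3)$ be the reciprocal of the circumradius of three points, and put $c^2(\nu)=\iiint c^2\,d\nu\,d\nu\,d\nu$. We use the following facts, all of which are treated in [21]. In the first three, $\nu=\rho\,dA$, where $dA$ is area measure and $\rho\ge0$ is bounded and compactly supported. The constants $c$ and $C$ are absolute.

**(a)** Melnikov's identity [16]:
$$c^2(\nu)=6\int\Big|\int\frac{d\nu(w)}{z-w}\Big|^2d\nu(z).$$

**(b)** Melnikov's inequality [16]: if $\nu(B(z,r))\le\Lambda r$ for all discs and $c^2(\nu)\le\Lambda^2\nu(\mathbb C)$, then $\gamma(\operatorname{supp}\nu)\ge c\,\nu(\mathbb C)/\Lambda$.

**(c)** The $T(1)$ theorem [17, 20]: if $\nu(B(z,r))\le\Lambda r$ for all discs and $c^2(\nu|_X)\le\Lambda^2\nu(X)$ for all Borel sets $X$, then the operator with kernel $1/(z-w)$ has norm at most $C\Lambda$ on $L^2(\nu)$.

**(d)** Outer regularity: if compact sets $K_n$ decrease to $K$, then $\gamma(K_n)\to\gamma(K)$.

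### 5.2. Two lemmas

Let $M_\lambda(\rho)$ be the norm on $L^2(\rho\,dA)$ of the operator with kernel $1/L_\lambda(z-w)$. It is finite for $|\lambda|<1$, because the kernel is locally integrable.

**Lemma 6.** *If $\int_{B(z,r)}\rho\,dA\le2r$ for all discs, then*
$$M_\lambda(\rho)\le C(1-|\lambda|)^{-2}\big(1+M_0(\rho)\big).$$

*Proof.* Put $\nu=\rho\,dA$. By (a), $c^2(\nu|_X)\le6M_0(\rho)^2\nu(X)$ for every Borel set $X$.

The quantity $c(z_1,z_2,z_3)$ is four times the area of the triangle divided by the product of its sides. The map $L_\lambda$ multiplies areas by $1-|\lambda|^2$ and lengths by at least $1-|\lambda|$. It therefore multiplies $c$ by at most $2(1-|\lambda|)^{-2}$.

The image of $\nu$ under $L_\lambda$ gives mass at most $2r/(1-|\lambda|)$ to any disc of radius $r$. Apply (c) to this image measure. ∎

**Lemma 7.** *Let $X\subset\mathbb C$ be compact, and let $R_\lambda$ be the operator on $L^2(X,dA)$ with kernel $1/L_\lambda(z-w)$. The operators $R_\lambda$, $\lambda\in\mathbb D$, form a bounded holomorphic family, and $R_{re^{2i\theta}}$ has a strong limit $R^\theta$ as $r\to1$.*

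*If $b$ is bounded on $X$ and $|b|^2$ has integral at most $1$ over almost every fibre of $x_\theta$, then $\|bR^\theta b\|\le\pi$.*

*Proof.* Holomorphy follows from the bound $|L_\lambda z|\ge(1-|\lambda|)|z|$ and dominated convergence. Write $z=e^{i\theta}(x+iy)$, $\lambda=re^{2i\theta}$ and $\delta=(1-r)/(1+r)$. Then
$$L_\lambda z=e^{i\theta}(1+r)(x+i\delta y).$$
After Fourier transformation in $x$, the operator acts in the variable $y$ with kernel
$$-\frac{\pi ie^{-i\theta}}{1+r}\big(\operatorname{sgn}\xi+\operatorname{sgn}(y-y')\big)e^{-\delta|\xi||y-y'|}.$$
The variables $y,y'$ range over a bounded interval. This proves uniform boundedness and, by dominated convergence, strong convergence to
$$R^\theta f(x,y)=-\frac{\pi ie^{-i\theta}}2\left[H\Big(\int f(\cdot,y')\,dy'\Big)(x)+\int\operatorname{sgn}(y-y')f(x,y')\,dy'\right].$$

By Cauchy–Schwarz, the function $x\mapsto\int|bf|\,dy$ has $L^2(\mathbb R)$ norm at most $\|f\|_2$, and the same holds with $g$ in place of $f$. So each of the two terms contributes at most $\frac\pi2\|f\|_2\|g\|_2$ to $|\langle bR^\theta bf,g\rangle|$. ∎

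### 5.3. The parameter domain

Put $Z=\{e^{2i\theta}:\theta\in\Theta\}$ and $d(\zeta)=\operatorname{dist}(\zeta,Z)$. Define
$$\Delta=\{r\zeta:\ \zeta\in\mathbb T,\ 0\le r<1-d(\zeta)/4\},\qquad Z'=\partial\Delta\cap\mathbb D.$$
Then $\Delta$ is a Lipschitz Jordan domain with boundary $Z\cup Z'$, and radial approach to its boundary is nontangential.

Let $\omega$ be its harmonic measure at $0$. By the theorem of F. and M. Riesz, $\omega$ and arclength have the same null sets, so $\kappa=\omega(Z)>0$. Let $\sigma=\sigma_\Theta$ be the measure $\kappa^{-1}\omega|_Z$, transferred to $\Theta$. Since $\Delta\subset\mathbb D$, we have $d\sigma\le d\theta/(\pi\kappa)$. If $Z=\mathbb T$, then $\Delta=\mathbb D$ and $d\sigma=d\theta/\pi$.

We claim that
$$\int_{Z'}\log\frac1{1-|\lambda|}\,d\omega(\lambda)<\infty. \tag{9}$$
By the hypothesis on $\Theta$, the nonnegative function $\mathbf 1_{\mathbb T\setminus Z}\log(2/d)$ is integrable on $\mathbb T$. Let $u$ be its Poisson integral.

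If $\lambda=r\zeta\in Z'$, then $1-r=d(\zeta)/4$. The arc $\{\zeta'\in\mathbb T:|\zeta'-\zeta|<d(\zeta)/2\}$ has harmonic measure in $\mathbb D$, seen from $\lambda$, bounded below by an absolute constant. On that arc, $0<d\le6(1-r)$. Hence
$$\log\frac1{1-|\lambda|}\le Cu(\lambda)+\log3\qquad(\lambda\in Z').$$
For $t<1$ we have $\int u(t\lambda)\,d\omega(\lambda)=u(0)$. Fatou's lemma gives $\int_{Z'}u\,d\omega\le u(0)$, which proves (9).

### 5.4. Smooth measures

Suppose that $\mu=m\,dA$, where $m$ is a smooth probability density with compact support $X$. Let $p_\theta$ be the density of $\mu_\theta$. Fix $\varepsilon>0$ and set
$$W_\theta(z)=\frac1{\varepsilon+p_\theta(x_\theta(z))},\qquad W(z)=\exp\int_\Theta\log W_\theta(z)\,d\sigma(\theta),\qquad\rho=mW.$$
The weights $W_\theta(z)$ are jointly continuous, $\pi$-periodic in $\theta$, and bounded above and away from zero.

The function $mW_\theta$ has integral at most $1$ over each fibre of $x_\theta$. Since $W\le\int W_\theta\,d\sigma$, it follows that
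$$\int_{B(z,r)}\rho\,dA\le2r. \tag{10}$$

We now show that $M_0(\rho)$ is bounded in terms of $\Theta$ alone. For $z\in X$, let $v(z,\cdot)$ be the bounded harmonic function in $\Delta$ whose boundary data are $\log W_\theta(z)$ at $e^{2i\theta}\in Z$ and the constant $\log W(z)$ on $Z'$. By the definitions of $\sigma$ and $W$,
$$v(z,0)=\kappa\log W(z)+(1-\kappa)\log W(z)=\log W(z).$$
Let $\tilde v(z,\cdot)$ be the harmonic conjugate vanishing at $0$, and put
$$b_\lambda(z)=\sqrt{m(z)}\;e^{(v(z,\lambda)+i\tilde v(z,\lambda))/2},\qquad \mathcal T_\lambda=b_\lambda R_\lambda b_\lambda.$$
By Lemma 7, $\mathcal T_\lambda$ is a bounded holomorphic family of operators on $L^2(X,dA)$ for $\lambda\in\Delta$. Since $b_0=\sqrt\rho$, we have $\|\mathcal T_0\|=M_0(\rho)$. Fix unit vectors $f,g$ and put $\phi(\lambda)=\langle\mathcal T_\lambda f,g\rangle$.

*Boundary values on $Z$.* By the theorems of Fatou and Fubini, for almost every $\theta\in\Theta$ the functions $b_{re^{2i\theta}}$ converge boundedly and almost everywhere to a function $b$ with $|b|^2=mW_\theta$. By Lemma 7, the boundary values of $\phi$ have modulus at most $\pi$ almost everywhere on $Z$.

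*Boundary values on $Z'$.* As $\lambda\to\lambda_0\in Z'$, the harmonic measure of $Z$ seen from $\lambda$ tends to $0$. Hence $|b_\lambda|\to\sqrt\rho$ uniformly. Also $R_\lambda\to R_{\lambda_0}$ in norm, since $|\lambda_0|<1$. Unimodular multipliers do not change operator norms, so
$$\limsup_{\lambda\to\lambda_0}|\phi(\lambda)|\le M_{\lambda_0}(\rho).$$

Insert these two bounds in the inequality $\log|\phi(0)|\le\int\log|\phi|\,d\omega$. Apply Lemma 6, which is allowed by (10), and take the supremum over $f,g$. This gives
$$\log M_0(\rho)\le\kappa\log\pi+(1-\kappa)\log\big(C(1+M_0(\rho))\big)+2\int_{Z'}\log\frac1{1-|\lambda|}\,d\omega.$$
Since $M_0(\rho)$ is finite and $\kappa>0$, it follows from (9) that $M_0(\rho)\le C_\Theta$.

By (a), $c^2(\rho\,dA)\le6C_\Theta^2\int\rho\,dA$. Combining this with (10), (b) and Jensen's inequality, we obtain
$$\gamma(X)\ge c_\Theta\int W\,d\mu\ge c_\Theta\exp\Big(-\int_\Theta\int_{\mathbb R}p_\theta\log(\varepsilon+p_\theta)\,dx\,d\sigma(\theta)\Big).$$
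The constant does not depend on $\varepsilon$ or $m$. Letting $\varepsilon\to0$ proves the theorem for smooth measures.

### 5.5. General measures

Let $\mu$ be any probability measure on $K$. Convolve it with a smooth probability density supported in $B(0,\delta)$. The result is supported in the closed $\delta$-neighbourhood $K_\delta$ of $K$.

Each of its projections is a convolution of $\mu_\theta$ with a probability density. By concavity of $-t\log t$, this projection has entropy at least $h(\mu_\theta)$. The smooth case therefore gives
$$\gamma(K_\delta)\ge c_\Theta\exp\int_\Theta h(\mu_\theta)\,d\sigma(\theta).$$
Let $\delta\to0$ and use (d). ∎
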